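\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\artanh}{artanh}

\title[Border strips and one-dependent processes]
{Border strips and two-valued one-dependent processes which are not block factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stationary one-dependent processes with two values are studied by means of the Schur functions of border strips. The series $((1+t)/(1-t))^\theta$, $\theta>0$, is shown to define such a process exactly when $\theta\ge1$. The process is a block factor of an i.i.d.\ sequence exactly when $\theta$ is an integer. Hence two values suffice for a one-dependent process to have no block representation of any length, and the meromorphic continuation conjecture of Polishchuk and Positselski is false. We also bound from below the error of every approximation of these examples by a block factor, and prove that the block factors form a meagre subset of the two-valued one-dependent processes.
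\end{abstract}

\maketitle

\section{Introduction}

A local rule applied to independent random variables produces a process with a finite range of dependence. If $(U_i)_{i\in\mathbf Z}$ is i.i.d.\ with values in any measurable space and $f$ is measurable, then
\begin{equation}\label{eq:block}
Y_i=f(U_i,U_{i+1},\dots,U_{i+k-1}),\qquad i\in\mathbf Z,
\end{equation}
is called a {\it $k$-block factor}, and so is any process with the same law. A stationary process $X$ is {\it one-dependent\/} if $(X_i)_{i<0}$ and $(X_i)_{i>0}$ are independent. Every two-block factor is one-dependent. It is an old problem to decide how far the converse holds (see \cite{J} and the history in \cite{HL}).

For a stationary process $X$ with the two values $+$ and $-$, we introduce the {\it run series}
\begin{equation}\label{eq:run}
E_X(t)=1+\sum_{n\ge0}a_n(X)\,t^{n+1},\qquad
a_n(X):=\PP(X_1=\dots=X_n=+),
\end{equation}
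where $a_0(X)=1$. The closest earlier results are the following.
\begin{itemize}
\item[(i)] Aaronson, Gilat, Keane and de Valk \cite{AGKV} found two-valued one-dependent processes which are not two-block factors. Their argument does not exclude longer blocks.
\item[(ii)] Burton, Goulet and Meester \cite{BGM} found a one-dependent process with four values which is not a $k$-block factor for any $k$. The one-dependent four-colouring of Holroyd and Liggett \cite{HL} is another such process.
\item[(iii)] A two-valued one-dependent process is determined by $E_X$, which Polishchuk and Positselski call its Hilbert series. They proved that it is meromorphic in the whole plane for two-block factors, and conjectured the same for all two-valued one-dependent processes \cite[Chapter 7]{PP}.
\end{itemize}
Results (i) and (ii) leave the smallest case undecided: is every two-valued one-dependent process a block factor of some length? We know of no published answer to this question or to the conjecture in (iii). We settle both in the negative.

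The first half of the argument (Sections \ref{sec:strip} and \ref{sec:construct}) is a construction. An inclusion-exclusion formula for border strips gives a recursion for the probabilities of words, and a sufficient condition for their positivity (Proposition \ref{prop:criterion}). From it we deduce that, for real $\theta>0$,
\begin{equation}\label{eq:family}
E_{X^\theta}(t)=\left(\frac{2\theta+t}{2\theta-t}\right)^{\theta}
\end{equation}
is the run series of a one-dependent process $X^\theta$ if and only if $\theta\ge1$ (Theorem \ref{thm:exist}). This family starts from fair coin tossing at $\theta=1$. As $\theta\to\infty$ it tends to the pattern of ascents and descents of an i.i.d.\ uniform sequence.

The second half (Section \ref{sec:hankel}) is an obstruction. The Hankel determinants of the run probabilities of a $k$-block factor are very small (Proposition \ref{prop:hankel}). This forces the run series to be meromorphic for every $k$ (Theorem \ref{thm:mero}).

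The two halves meet in Section \ref{sec:main}. The process $X^\theta$ is a block factor only for integer $\theta$ (Theorem \ref{thm:main}). For the other $\theta$ we obtain lower bounds for the distance to the $k$-block factors and for the tail of any finitary coding (Theorem \ref{thm:quant} and Corollary \ref{cor:finitary}). Finally, a typical two-valued one-dependent process is not a block factor, and examples exist at every density (Theorem \ref{thm:generic}). The particular processes of \cite{AGKV} have polynomial run series, and our method does not decide whether they are block factors.

\section{Border strips and one-dependent processes}\label{sec:strip}

We first recall how two-valued one-dependent processes are described by symmetric functions. The description is known \cite{PP,BDF}, and we include the short proofs. The letters $+$ and $-$ are identified with the numbers $1$ and $-1$.

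\subsection{Border strip functions}

For a word $w=w_1\dots w_{n-1}$ in the letters $\pm$, where $n\ge1$, put
\begin{equation*}
r_w=\sum x_{i_1}x_{i_2}\cdots x_{i_n}.
\end{equation*}
The sum is over the sequences in a totally ordered alphabet such that $i_j<i_{j+1}$ when $w_j=+$, and $i_j\ge i_{j+1}$ when $w_j=-$. This is the skew Schur function of a border strip with $n$ boxes \cite[I.5]{Ma}. If all letters of $w$ are $+$, it is the elementary symmetric function $e_n$. Concatenating two sequences gives
\begin{equation}\label{eq:concat}
r_ur_v=r_{(u,+,v)}+r_{(u,-,v)}
\end{equation}
for all words $u$ and $v$, possibly empty.

By induction on the number of letters $-$, the relation (\ref{eq:concat}) expresses $r_w$ as a polynomial in $e_1,e_2,\dots$, homogeneous of degree $n$ when $\deg e_j=j$. The same induction shows that a family of numbers satisfying (\ref{eq:concat}) is determined by its values on the words $+\dots+$.

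\begin{defn}
Let $E(t)$ be a real formal power series with constant term $1$. We write $r_w(E)$ for the result of replacing each $e_j$ in $r_w$ by the coefficient of $t^j$ in $E$. The series $E$ is {\it positive\/} if $r_w(E)\ge0$ for all $w$.
\end{defn}

\subsection{Positive series and processes}

\begin{prop}\label{prop:corr}
The map $X\mapsto E_X$ is a bijection from the laws of stationary one-dependent processes with values $\pm$ onto the positive series of the form $1+t+\cdots$. Moreover,
\begin{equation}\label{eq:prob}
\PP(X_1\dots X_{n-1}=w)=r_w(E_X).
\end{equation}
\end{prop}

\begin{proof}
The word probabilities of a one-dependent process satisfy (\ref{eq:concat}). They agree with $r_w(E_X)$ on the words $+\dots+$, so (\ref{eq:prob}) holds. Thus $E_X$ is positive and determines the law of $X$.

Conversely, let $E=1+t+\cdots$ be positive. Then $r_\emptyset(E)=1$. The cases of (\ref{eq:concat}) in which $u$ or $v$ is empty are Kolmogorov's consistency conditions. Hence the $r_w(E)$ are the word probabilities of a stationary process. The general case of (\ref{eq:concat}) says that this process is one-dependent.
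\end{proof}

\begin{lem}\label{lem:product}
Let $E$ and $F$ be positive, and let $c>0$. Then $E(ct)$ and $E(t)F(t)$ are positive, and $r_w(EF)\ge r_w(E)$ for all $w$.
\end{lem}

\begin{proof}
The claim on $E(ct)$ follows from homogeneity. For the product, take the union of two alphabets, with the first entirely below the second. The generating series of the $e_n$ of the union is the product of the two generating series.

Group the sequences in $r_w$ according to the set of positions occupied by the second alphabet. This set cuts $\{1,\dots,n\}$ into maximal segments lying in one alphabet, and it fixes the comparison across each cut. Its contribution is therefore zero or a product of border strip functions, one for each segment. So $r_w(EF)$ is a sum of products of numbers $r_u(E)$ and $r_v(F)$. The empty set of positions contributes $r_w(E)$.
\end{proof}

\subsection{An inclusion-exclusion formula}

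For a series $E$ with constant term $1$, we set
\begin{equation*}
M(t)=\sum_{n\ge1}M_nt^n:=\frac{E(t)-1}{E(t)+1}.
\end{equation*}
Given $S\subset\{1,\dots,n-1\}$, join $j$ to $j+1$ for each $j\in S$. This divides $\{1,\dots,n\}$ into intervals $I$. Put $M_S=\prod_I M_{|I|}$ and $w^S=\prod_{j\in S}w_j$.

\begin{prop}\label{prop:expansion}
For every word $w$ of length $n-1$,
\begin{equation}\label{eq:expansion}
r_w(E)=2\sum_{S\subset\{1,\dots,n-1\}}w^SM_S .
\end{equation}
\end{prop}

\begin{proof}
Sum the right hand side over the two values of one letter $w_j$. The terms with $j\in S$ cancel, while the others are doubled and factorize. So the right hand side satisfies (\ref{eq:concat}). Its generating series over the words $+\dots+$ is $2M/(1-M)=E-1$. These two properties determine $r_w(E)$.
\end{proof}

\section{Construction of the processes}\label{sec:construct}

\subsection{A criterion for positivity}

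The induction in the next proof is of the kind used for the local lemma (cf.\ \cite{Sh}). We apply it to the coefficients of the reciprocal of $M$.

\begin{prop}\label{prop:criterion}
Let $\theta\ge1$, and let $C(t)=1+\sum_{j\ge1}c_jt^j$ be a real series with
\begin{equation}\label{eq:small}
\sum_{j\ge1}|c_j|\le\theta-1 .
\end{equation}
Put $E=(C+\theta t)/(C-\theta t)$. For any infinite sequence of signs $w_1,w_2,\dots$, the numbers
\begin{equation*}
Z_0=1,\qquad Z_n=\tfrac12\,r_{w_1\dots w_{n-1}}(E)\quad(n\ge1)
\end{equation*}
satisfy $Z_0\le Z_1\le Z_2\le\cdots$. In particular, $r_w(E)>0$ for all $w$.
\end{prop}

\begin{proof}
Here $M=\theta t/C$. Let $\sigma_n=w_1\cdots w_{n-1}$, so that $\sigma_1=1$. If the last interval in (\ref{eq:expansion}) has $j$ elements, it carries the sign $w_{n-j+1}\cdots w_{n-1}=\sigma_n\sigma_{n-j+1}$. Therefore
\begin{equation*}
\sigma_nZ_n=\sum_{j=1}^nM_j\,\sigma_{n-j+1}Z_{n-j},\qquad n\ge1 .
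\end{equation*}
In terms of series, this reads
\begin{equation*}
C(t)\sum_{n\ge1}\sigma_nZ_nt^n=\theta t\sum_{n\ge0}\sigma_{n+1}Z_nt^n .
\end{equation*}
Taking the coefficient of $t^n$ and multiplying by $\sigma_n$, we get
\begin{equation}\label{eq:recursion}
Z_n=\theta Z_{n-1}-\sum_{j=1}^{n-1}c_j\,\sigma_n\sigma_{n-j}\,Z_{n-j}.
\end{equation}
If $1=Z_0\le\dots\le Z_{n-1}$, then (\ref{eq:small}) and (\ref{eq:recursion}) give
\begin{equation*}
Z_n\ge\theta Z_{n-1}-(\theta-1)Z_{n-1}=Z_{n-1}.\qedhere
\end{equation*}
\end{proof}

\subsection{The series $E_\theta$}

For real $\theta>0$ we put
\begin{equation*}
E_\theta(t)=\left(\frac{1+t}{1-t}\right)^\theta=1+2\theta t+\cdots .
\end{equation*}
The associated series $M$ is $\tanh(\theta\artanh t)$. Thus $E_\theta=(C+\theta t)/(C-\theta t)$ with the even series
\begin{equation}\label{eq:C}
C(t)=\theta t\coth(\theta\artanh t).
\end{equation}

\begin{lem}\label{lem:coeff}
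If $1\le\theta\le2$, the coefficients $c_j$ of (\ref{eq:C}) are nonnegative, and $\sum_{j\ge1}c_j=\theta-1$.
\end{lem}

\begin{proof}
For $\theta=1$ we have $C=1$, so let $\theta>1$. The function $y=\coth(\theta\artanh t)$ satisfies $(1-t^2)y'=\theta(1-y^2)$. For $D=C-1$ this becomes
\begin{equation}\label{eq:ric}
(1-t^2)\,tD'+(1+t^2)D=(\theta^2-1)t^2-D^2 .
\end{equation}
Hence $c_2=(\theta^2-1)/3$, which lies in $(0,1]$. As in the first step of the classical continued fraction for $y$, write
\begin{equation*}
D=\frac{c_2t^2}{1-G},\qquad G=\sum_{j\ge1}g_jt^{2j}.
\end{equation*}
Substitution in (\ref{eq:ric}) gives
\begin{equation*}
tG'+3G=(1-c_2)t^2+t^2(tG'-G)+3G^2 .
\end{equation*}
That is, $5g_1=1-c_2$ and
\begin{equation*}
(2j+3)g_j=(2j-3)g_{j-1}+3\sum_{i=1}^{j-1}g_ig_{j-i},\qquad j\ge2 .
\end{equation*}
So all $g_j$ are nonnegative, and therefore so are all $c_j$.

For $|t|<1$ we have $|\operatorname{Im}(\theta\artanh t)|<\theta\pi/4\le\pi/2$. It follows that $C$ is holomorphic in the unit disc. Since $C(t)\to\theta$ as $t\uparrow1$, monotone convergence gives $1+\sum_j c_j=\theta$.
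\end{proof}

\begin{thm}\label{thm:exist}
Let $\theta>0$. A stationary one-dependent process $X^\theta$ with the run series (\ref{eq:family}) exists if and only if $\theta\ge1$. In that case every word has positive probability, and the law of $X^\theta$ is invariant under time reversal and under the exchange of $+$ and $-$.
\end{thm}

\begin{proof}
The series (\ref{eq:family}) is $E_\theta(t/2\theta)$. By Proposition \ref{prop:corr} and homogeneity, the process exists if and only if $E_\theta$ is positive.

For $1\le\theta\le2$, Lemma \ref{lem:coeff} and Proposition \ref{prop:criterion} give $r_w(E_\theta)>0$ for all $w$. Since $E_{\theta+1}=E_\theta E_1$, Lemma \ref{lem:product} extends this to all $\theta\ge1$. The right hand side of (\ref{eq:expansion}) does not change when $w$ is reversed. As $M$ is odd, only intervals of odd length contribute to it, so $|S|$ is even in every nonzero term. This gives the second symmetry.

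Conversely, suppose that $E_\theta=\sum_n e_nt^n$ is positive. By (\ref{eq:concat}) we have $0\le e_{m+n}\le e_me_n$. If $e_n<1$ for some $n$, the coefficients decay exponentially, which is impossible because $E_\theta(t)\to\infty$ as $t\uparrow1$. Hence $E_\theta(t)\ge1/(1-t)$ on $[0,1)$, and so $\theta\ge1$.
\end{proof}

\begin{exm}\label{exm:integer}
{\it The case of an integer $\theta$} (cf.\ the enriched $P$-partitions of \cite{St}). Let $V_i$ be uniform on $\{1,\dots,\theta\}$ and let $\epsilon_i$ be fair signs, all independent. Let $Y_i$ be the sign of $V_{i+1}-V_i$ if this difference is nonzero, and let $Y_i=\epsilon_i$ otherwise. This is a two-block factor of the pairs $(V_i,\epsilon_i)$. A run of $+$ requires the $V_i$ to be weakly increasing, and each tie costs a factor $1/2$. Thus
\begin{equation*}
E_Y(t)=\Bigl(1+\sum_{m\ge1}2^{1-m}(t/\theta)^m\Bigr)^\theta=E_\theta(t/2\theta),
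\end{equation*}
and $Y$ has the law of $X^\theta$.
\end{exm}

\begin{exm}
{\it The case $\theta=3/2$.} We have
\begin{equation*}
C=1+\tfrac5{12}t^2+\tfrac7{144}t^4+\cdots,\qquad
E_{3/2}=1+3t+\tfrac92t^2+\tfrac{11}2t^3+\tfrac{51}8t^4+\cdots .
\end{equation*}
The recursion (\ref{eq:recursion}) gives $Z_1=\frac32$, $Z_2=\frac94$ and $Z_3=\frac{27}8-\frac58w_1w_2$. A word of length $n-1$ has probability $2Z_n/3^n$. For instance, $++$ and $+-$ have the probabilities $11/54$ and $16/54$.
\end{exm}

\section{Hankel determinants of block factors}\label{sec:hankel}

The processes in this section need not be one-dependent. Transfer operators for block factors go back to \cite{dV}, and their Fredholm theory was used for $k=2$ in \cite{PP}.

\subsection{Transfer operator}

Let $Y$ be a stationary process with values $\pm$, and let $q(y)=\sum_mq_my^m$ be a real polynomial. We put $|q|=\sum_m|q_m|$ and
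\begin{equation*}
b_n=\sum_mq_m\,a_{n+m}(Y),\qquad
H_{L,N}(Y,q)=\bigl(b_{L+i+j}\bigr)_{0\le i,j<N}.
\end{equation*}

\begin{prop}\label{prop:hankel}
If $Y$ is a $k$-block factor, then for all $q$, $L\ge0$ and $N\ge1$,
\begin{equation}\label{eq:hankel}
\bigl|\det H_{L,N}(Y,q)\bigr|^{1/N}\le|q|\,N^{-\lfloor L/k\rfloor/2}.
\end{equation}
\end{prop}

\begin{proof}
Represent $Y$ as in (\ref{eq:block}). Let $\nu$ be the law of $U_0$, and let $\chi$ be the indicator function of $\{f=+\}$. On the real space $L^2(\nu^k)$ define
\begin{equation*}
(A\phi)(u_1,\dots,u_k)=\chi(u_1,\dots,u_k)\int\phi(u_2,\dots,u_k,v)\,d\nu(v).
\end{equation*}
Jensen's inequality gives $\|A\|\le1$. By iteration, $(A^n\phi)(u_1,\dots,u_k)$ equals
\begin{equation*}
\int\prod_{j=1}^n\chi(u_j,\dots,u_{j+k-1})\;\phi(u_{n+1},\dots,u_{n+k})\,
d\nu(u_{k+1})\cdots d\nu(u_{k+n}).
\end{equation*}
In particular, $a_n(Y)=\langle1,A^n1\rangle$. Taking $n=k$, we also see that $A^k$ is an integral operator whose kernel has the values $0$ and $1$. Its singular values $s_1\ge s_2\ge\cdots$ therefore satisfy $\sum s_i^2\le1$. By the inequality of arithmetic and geometric means, its $N$th exterior power has norm
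\begin{equation*}
\bigl\|\textstyle\bigwedge^NA^k\bigr\|=s_1\cdots s_N\le N^{-N/2}.
\end{equation*}
Hence $\|\bigwedge^NA^L\|\le N^{-N\lfloor L/k\rfloor/2}$.

Put $\phi_i=(A^*)^i1$ and $\psi_j=A^jq(A)1$. Then $\|\phi_i\|\le1$, $\|\psi_j\|\le|q|$ and $b_{L+i+j}=\langle\phi_i,A^L\psi_j\rangle$. So
\begin{equation*}
\det H_{L,N}(Y,q)=\bigl\langle\phi_0\wedge\dots\wedge\phi_{N-1},\
(\textstyle\bigwedge^NA^L)(\psi_0\wedge\dots\wedge\psi_{N-1})\bigr\rangle .
\end{equation*}
The two wedge products have norms at most $1$ and $|q|^N$, which proves (\ref{eq:hankel}).
\end{proof}

\subsection{Meromorphic continuation}

We use the following classical result.

\begin{thm}[Hadamard \cite{H}]\label{thm:hadamard}
Let $F=\sum_na_nt^n$ converge near $0$. Put $l_0=1$ and
\begin{equation*}
l_N=\limsup_{L\to\infty}\bigl|\det(a_{L+i+j})_{0\le i,j<N}\bigr|^{1/L},\qquad N\ge1 .
\end{equation*}
Let $R_N$ be the radius of the largest open disc about $0$ to which $F$ extends meromorphically with at most $N$ poles, counted with multiplicity. Then $R_N=l_N/l_{N+1}$, where the quotient means $\infty$ if $l_{N+1}=0$.
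\end{thm}

\begin{thm}\label{thm:mero}
Suppose that, for some $k$, a stationary process $Y$ satisfies (\ref{eq:hankel}) with $q=1$ for all $L$ and $N$. Then $E_Y$ extends meromorphically to $\mathbf C$. In particular, this holds for every block factor.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:hadamard} to $F=(E_Y-1)/t$. If $F$ has no meromorphic extension to $\mathbf C$, then all $R_N$ are bounded by one finite number $R$. It follows that $l_N\ge R^{-N}$ for all $N$. But (\ref{eq:hankel}) gives $l_N\le N^{-N/2k}$, a contradiction for $N>R^{2k}$.
\end{proof}

\section{Processes which are not block factors}\label{sec:main}

\subsection{The family $X^\theta$}

\begin{thm}\label{thm:main}
Let $\theta\ge1$. If $\theta$ is an integer, the two-valued one-dependent process $X^\theta$ is a two-block factor. Otherwise it is not a $k$-block factor for any $k$.
\end{thm}

\begin{proof}
The first assertion is Example \ref{exm:integer}. As $t\uparrow2\theta$, the function (\ref{eq:family}) is asymptotic to a nonzero constant times $(2\theta-t)^{-\theta}$. If $\theta$ is not an integer, no function meromorphic at $2\theta$ behaves in this way. Now apply Theorem \ref{thm:mero}.
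\end{proof}

The run series of any two-valued one-dependent process is meromorphic in the disc $|t|<2$ (cf.\ \cite[Chapter 7]{PP}). Indeed, (\ref{eq:prob}) and (\ref{eq:expansion}) show that $2^nM_n$ is the expectation of the product $X_1\cdots X_{n-1}$. So $M$ converges in this disc, and $E_X=(1+M)/(1-M)$. Letting $\theta$ decrease to $1$ in (\ref{eq:family}), we obtain

\begin{cor}\label{cor:PP}
The meromorphic continuation conjecture of Polishchuk and Positselski is false. The largest disc about $0$ to which the run series of all two-valued one-dependent processes extend meromorphically has radius $2$.
\end{cor}

\subsection{Distance from block factors}

The next theorem is a quantitative form of Theorem \ref{thm:main}. Its proof does not use Theorem \ref{thm:hadamard}.

\begin{thm}\label{thm:quant}
Let $\theta>1$ be a non-integer. There is a constant $K=K(\theta)$ with the following property. For every $k\ge1$ and every $k$-block factor $Y$ with values $\pm$, there is $n\le K^k$ such that
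\begin{equation*}
\bigl|a_n(Y)-a_n(X^\theta)\bigr|\ge\exp(-K^k).
\end{equation*}
\end{thm}

\begin{proof}
Let $d=\lceil\theta\rceil$ and $q(y)=(1-2\theta y)^d$. By (\ref{eq:run}) and (\ref{eq:family}),
\begin{equation*}
a_n(X^\theta)=\frac1{2\pi i}\oint_{|y|=1}y^n\left(\frac{2\theta y+1}{2\theta y-1}\right)^\theta dy .
\end{equation*}
After multiplication by $q(y)$ the integrand is bounded near the cut $[-1/2\theta,1/2\theta]$, and we may shrink the contour onto the cut. For the numbers $b_n$ of $X^\theta$ we obtain
\begin{equation}\label{eq:moment}
b_n=\frac{\sin\pi\theta}{\pi}\int_{-1/2\theta}^{1/2\theta}
y^n(1+2\theta y)^\theta(1-2\theta y)^{d-\theta}\,dy .
\end{equation}
Note that $\sin\pi\theta\ne0$, and let $\eta$ be its sign.

Let $N$ be a positive even integer and $H=H_{N,N}(X^\theta,q)$. Put $\delta=1/6\theta$ and $I=[\delta,2\delta]$. For a real polynomial $p(y)=\sum_{i<N}p_iy^i$, formula (\ref{eq:moment}) gives
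\begin{equation*}
\eta\sum_{i,j}b_{N+i+j}\,p_ip_j\ge c\,\delta^N\int_Ip(y)^2\,dy,
\end{equation*}
where $c>0$ depends only on $\theta$. Expand $p$ in the orthonormal Legendre polynomials of $I$. By their three-term recurrence, the coefficient vector of the one of degree $j$ has Euclidean norm at most $\Gamma^{j+1}$, for some $\Gamma=\Gamma(\theta)\ge1$. Hence $\sum_ip_i^2\le N\Gamma^{2N}\int_Ip^2$. So there is $\gamma=\gamma(\theta)\in(0,1)$ such that, for every even $N$, all eigenvalues of the symmetric matrix $\eta H$ are at least $\gamma^N$.

Fix an integer $B>2|q|/\gamma$, and take $N=2kB^{2k}$. Suppose that
\begin{equation}\label{eq:close}
\bigl|a_n(Y)-a_n(X^\theta)\bigr|\le\frac{\gamma^N}{2N|q|}
\qquad\mbox{for all $n\le3N+d$.}
\end{equation}
Then $H'=H_{N,N}(Y,q)$ differs from $H$ by at most $\gamma^N/2$ in operator norm. All eigenvalues of $\eta H'$ are therefore at least $\gamma^N/2$. Together with Proposition \ref{prop:hankel}, this gives
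\begin{equation*}
\frac{\gamma^N}2\le|\det H'|^{1/N}\le|q|\,N^{-N/2k}\le|q|\,B^{-N}.
\end{equation*}
Thus $(\gamma B)^N\le2|q|$, which contradicts $\gamma B>2|q|>1$. So (\ref{eq:close}) fails for some $n\le3N+d$. Since $N\le(2B^2)^k$, the theorem follows.
\end{proof}

Every finite-valued one-dependent process $X$ is a {\it finitary\/} factor of an i.i.d.\ sequence $(U_i)$ \cite{Sp}. This means that $X$ is a shift-equivariant function of $(U_i)$ whose {\it coding radius} $R$, the least $r$ such that the observed values $U_{-r},\dots,U_r$ determine $X_0$, is almost surely finite.

\begin{cor}\label{cor:finitary}
Let $\theta>1$ be a non-integer. There is $K'=K'(\theta)$ such that every finitary coding of $X^\theta$ satisfies $\PP(R>r)\ge\exp(-(K')^r)$ for all $r\ge1$.
\end{cor}

\begin{proof}
Put $Y_i=X^\theta_i$ if the coding radius at the site $i$ is at most $r$, and $Y_i=+$ otherwise. Then $Y$ is a $k$-block factor with $k=2r+1$, and $|a_n(Y)-a_n(X^\theta)|\le n\,\PP(R>r)$. By Theorem \ref{thm:quant}, $\PP(R>r)\ge K^{-k}\exp(-K^k)$.
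\end{proof}

We do not know whether this doubly exponential order can be attained.

\subsection{Typical processes}

Let $\mathcal D$ be the set of laws of stationary one-dependent processes with values $\pm$, with the topology of convergence of word probabilities. It is compact and metrizable.

\begin{thm}\label{thm:generic}
\ \begin{itemize}
\item[(i)] The block factors form a meagre subset of $\mathcal D$.
\item[(ii)] For every $p\in(0,1)$, some process in $\mathcal D$ has $\PP(X_0=+)=p$ and is not a block factor.
\item[(iii)] For every $\delta>0$, some process in $\mathcal D$ is not a block factor and satisfies
\begin{equation*}
\Bigl|\PP\bigl(X_0=+\mid X_i,\ i\ne0\bigr)-\tfrac12\Bigr|\le\delta\quad\mbox{almost surely.}
\end{equation*}
\end{itemize}
\end{thm}

\begin{proof}
(i) Let $\mathcal F_k\subset\mathcal D$ be defined by the inequalities (\ref{eq:hankel}) with $q=1$. It is closed and contains all $k$-block factors in $\mathcal D$. It suffices to show that its interior is empty. For $X\in\mathcal F_k$ and $0<\varepsilon<1$, consider
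\begin{equation}\label{eq:perturb}
E_X\bigl((1-\varepsilon)t\bigr)\,E_{3/2}(\varepsilon t/3).
\end{equation}
By Lemma \ref{lem:product} and Proposition \ref{prop:corr}, this is the run series of a process $X^{(\varepsilon)}\in\mathcal D$. By (\ref{eq:prob}), $X^{(\varepsilon)}\to X$ as $\varepsilon\to0$. The first factor of (\ref{eq:perturb}) is a nonzero meromorphic function on $\mathbf C$ by Theorem \ref{thm:mero}, and the second factor is not meromorphic. So the product is not meromorphic, and $X^{(\varepsilon)}\notin\mathcal F_k$.

(ii) In (\ref{eq:perturb}), let $X$ be i.i.d.\ with $\PP(X_0=+)=p'$. The coefficient of $t^2$ is $\frac12+(1-\varepsilon)^2(p'-\frac12)$. For small $\varepsilon$ we can choose $p'\in(0,1)$ to make it equal to $p$.

(iii) Apply Proposition \ref{prop:criterion} with
\begin{equation*}
\theta=1+\varepsilon,\qquad C(t)=1-\varepsilon\log(1-t^2/4),\qquad\varepsilon>0 .
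\end{equation*}
The condition (\ref{eq:small}) holds because $\log(4/3)<1$. Let $X$ be the process with the run series $E(t/2\theta)$. Since $C=\theta t(E+1)/(E-1)$ is not meromorphic in $\mathbf C$, neither is $E$. Hence $X$ is not a block factor.

Let $u$ and $v$ be words of lengths $m-1$ and $n-1$. Let $Z_i$ and $Z'_j$ be the numbers of Proposition \ref{prop:criterion} for $u$ and for the reverse of $v$. In (\ref{eq:expansion}) for the word $(u,+,v)$, separate the sets $S$ which contain the position between $u$ and $v$. This gives
\begin{equation*}
\frac{r_{(u,+,v)}(E)}{r_u(E)\,r_v(E)}
=\frac12+\frac12\sum_{i=1}^m\sum_{j=1}^n\pm M_{i+j}\,
\frac{Z_{m-i}}{Z_m}\,\frac{Z'_{n-j}}{Z'_n}.
\end{equation*}
The left hand side is the conditional probability that $X_0=+$, given $u$ immediately to the left and $v$ immediately to the right. All the ratios on the right lie in $[0,1]$. So this probability differs from $1/2$ by at most $\frac12\sum_{l\ge2}(l-1)|M_l|$. By martingale convergence, the same bound holds given all $X_i$ with $i\ne0$.

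For small $\varepsilon$, the function $M=\theta t/C$ is holomorphic on $|t|\le3/2$ and equals $t+O(\varepsilon)$ there. By Cauchy's estimates the bound is $O(\varepsilon)$, which proves (iii).
\end{proof}

\end{document}
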